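\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\title[Symmetry breaking]{Symmetry breaking for embedded hypersurfaces with symmetric boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$, and let $G$ be any nontrivial compact connected subgroup of $SO(n+1)$ that is not transitive on $S^n$. We construct a compact embedded hypersurface of nonzero constant mean curvature (CMC) in $\R^{n+1}$ which has connected $G$-invariant boundary but is not $G$-invariant. The case $G=SO(n)$ disproves the spherical cap conjecture in every dimension $n\ge3$: whenever $p+q=n$, a round $(n-1)$-sphere bounds infinitely many embedded CMC hypersurfaces homeomorphic to $S^p\times S^q$ minus a ball. For $n\ge4$ these include simply connected examples. The proof resolves a branched cover of the sphere by means of a Cauchy problem and a degree argument. For minimal hypersurfaces we decide whether symmetry is inherited for all $G$, apart from five families of orbits.
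\end{abstract}

\maketitle

\section{Introduction}

Solutions of Plateau problems are often as symmetric as their boundaries. Theorems of this kind were proved by Lawson \cite{La} for area-minimizing currents and by Schoen \cite{Sc} for minimal hypersurfaces. Ma, Qian, Wu and Zhang \cite{MQWZ} asked in general which symmetries are inherited from the boundary. For continuous groups and embedded hypersurfaces, their question takes the following form.

\begin{problem}\label{P}
For which compact connected groups $G\subset SO(n+1)$ is every compact embedded CMC (or minimal) hypersurface in $\R^{n+1}$ with connected $G$-invariant boundary itself $G$-invariant?
\end{problem}

It is shown in \cite{MQWZ} that the symmetry is inherited, for every $G$, if the boundary is real analytic, lies in a hypersphere, and \emph{the contact angle is also $G$-invariant}. Problem \ref{P} prescribes the boundary alone. We require it to be connected because several coaxial circles can bound non-rotational minimal surfaces \cite{Mo,GH}.

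The best known case is $G=SO(n)$. Here the expected answer is the \emph{spherical cap conjecture}: a compact embedded hypersurface of nonzero constant mean curvature bounded by a round $(n-1)$-sphere is a spherical cap. It was formulated for surfaces in \cite{EBMR}; see \cite{AM,ALM} for general $n$. It holds if the hypersurface avoids the exterior of its boundary in the boundary hyperplane (Koiso \cite{Ko}), or is transverse to that hyperplane along the boundary \cite{EBMR}. Al\'{\i}as and Malacarne \cite{AM} proved its analogue for every higher order mean curvature. For immersed surfaces in $\R^3$, Kapouleas \cite{Ka} found non-spherical examples of higher genus, while Espinar \cite{Es} and Maximo and Nunes \cite{MN} recently proved that a simply connected one must be a cap.

We solve Problem \ref{P} for CMC hypersurfaces of dimension $n\ge3$: no continuous symmetry is inherited.

\begin{theorem}\label{thmG}
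Let $n\ge3$, and let $G\subset SO(n+1)$ be a nontrivial compact connected subgroup that is not transitive on $S^n$. Then there is a compact connected embedded hypersurface in $\R^{n+1}$ of nonzero constant mean curvature which has connected $G$-invariant boundary and is not $G$-invariant.
\end{theorem}

A transitive group has no invariant boundaries, so the hypothesis on $G$ is necessary. The hardest case is that of a round boundary, and it is our main theorem.

\begin{theorem}\label{main}
Let $n\ge3$ and $n=p+q$ with $p,q\ge1$. A round $(n-1)$-sphere in $\R^{n+1}$ bounds infinitely many pairwise non-congruent compact embedded hypersurfaces of nonzero constant mean curvature, smooth up to the boundary, each of which
\begin{itemize}
\item[(i)] is homeomorphic to $S^p\times S^q$ with an open ball removed;
\item[(ii)] is invariant under $O(p)\times O(q)$;
\item[(iii)] has non-constant contact angle along the boundary.
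\end{itemize}
In particular, the spherical cap conjecture is false in every dimension $n\ge3$.
\end{theorem}

\begin{remark}
For $p,q\ge2$ these hypersurfaces are simply connected. Thus for $n\geq 4$ embeddedness and simple connectivity together do not force a cap, whereas for $n=2$ simple connectivity alone does \cite{Es,MN}. We do not know whether a topological ball can occur for $n\ge3$. Higher dimensions are our subject, although no step of the construction excludes $p=q=1$.
\end{remark}

For minimal hypersurfaces the answer depends on the group. If $G$ has cohomogeneity two on $\R^{n+1}$, its principal orbits in $S^n$ are isoparametric hypersurfaces. We write $g$ for their number of distinct principal curvatures and $m_1,m_2$ for the multiplicities.

\begin{theorem}\label{thmM}
Let $n\geq3$, and let $G\subset SO(n+1)$ be a nontrivial compact connected subgroup. Suppose that on $\R^{n+1}$ either
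\begin{itemize}
\item[(i)] $G$ has cohomogeneity at least three, or
\item[(ii)] $G$ has cohomogeneity two and $n+1<4(g-1)$.
\end{itemize}
Then there is a compact embedded minimal hypersurface which has connected $G$-invariant boundary and is not $G$-invariant.
\end{theorem}

\begin{remark}
In case (ii) the boundary is a single orbit. By the classification in \cite{HL}, this case consists of the seven families
\begin{align*}
(g;m_1,m_2)={}&(3;1,1),\ (4;1,1),\ (4;1,2),\ (4;1,3),\\
&(4;2,2),\ (6;1,1),\ (6;2,2).
\end{align*}
Known results imply that symmetry is inherited for all other families (Proposition \ref{pos}), except possibly $(3;2,2)$, $(4;2,3)$, $(4;1,4)$, $(4;1,5)$ and $(4;1,6)$. We leave these five open.
\end{remark}

To prove Theorem \ref{main} we glue one large and two small spherical caps into a branched hypersurface with round boundary. Its branch locus lies on the boundary, and we replace it by a family of small halves of Enneper's surface. Half of Enneper's surface was studied by White \cite{Wh}, and the relation between Enneper surfaces and branch points is used, for instance, in \cite{An}. The replacement requires a Jacobi field that vanishes to second order at the branch locus and separates the two small caps. We find it by a degree argument in two parameters, the radius of the boundary and the position of the branch locus.

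Section \ref{sec2} introduces the branched hypersurface and two Dirichlet-to-Neumann operators. Section \ref{sec3} treats its Jacobi fields, Section \ref{sec4} describes the resolution of the branch locus, and Section \ref{sec5} proves Theorem \ref{main}. Theorem \ref{thmG} is completed in Section \ref{sec6}, and minimal hypersurfaces are discussed in Section \ref{sec7}. The Cauchy problem of Section \ref{sec4} is solved in Appendix \ref{secA}.

\section{Preliminaries}\label{sec2}

Mean curvature always means the sum of the principal curvatures. Until the end of Section \ref{sec5}, \emph{invariant} means invariant under $O(p)\times O(q)$.

\subsection{The branched sphere}
Put $\lambda=\sech y$ and $T=\tanh y$, and write points of $\R^p\times\R^q\times\R$ as
\[
(x,x',x_{n+1})=e^t(\lambda\cos s\ \xi,\ \lambda\sin s\ \xi',\ T),
\]
where $\xi\in S^{p-1}$, $\xi'\in S^{q-1}$ and $0\le s\le\pi/2$. The unit sphere $S^n=\{t=0\}$ has metric $\lambda^2(dy^2+g_{S^{n-1}})$, poles $y=\pm\infty$, and Jacobi operator
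\[
L=\Delta+n=\lambda^{-2}\big(\partial_y^2-(n-2)T\partial_y+\Delta_{S^{n-1}}\big)+n .
\]
Note that $LT=0$.

Let $0<b\le1$ and $0<\alpha<\pi/2$. The round sphere $\Gamma=\{y=b\}\subset S^n$, which we identify with $S^{n-1}$, bounds a small cap $D=\{y\ge b\}$ and a large cap $E=\{y\le b\}$. Divide $\Gamma$ into $I_+=\{s\le\alpha\}$ and $I_-=\{s\ge\alpha\}$, and let $N=I_+\cap I_-\cong S^{p-1}\times S^{q-1}$.

\begin{definition}
The \emph{branched sphere} $M=M_{b,\alpha}$ is obtained from $E$ and two copies $D_+,D_-$ of $D$ by gluing $D_\pm$ to $E$ along $I_\pm$. We denote by $\pi:M\to S^n$ the natural map.
\end{definition}

The boundary $\partial M$ consists of the copies of $I_\mp$ in $D_\pm$, and $\pi$ maps it bijectively onto $\Gamma$. Away from $N$, $\pi$ is an immersion, by which we pull back the metric, the coordinates and $L$. For small $\delta>0$, a neighborhood of $N$ in $M$ is the product of $N$ with the half-disk $\{|\zeta|\le1,\ \im\zeta\ge0\}$, where
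\begin{equation}\label{zeta}
w:=(s-\alpha)+i(y-b)=\delta\zeta^3 .
\end{equation}
The three successive sectors of angle $\pi/3$ belong to $D_+$, $E$ and $D_-$.

Identify each cap with $B^p\times B^q$ so that $I_+=S^{p-1}\times B^q$ and $I_-=B^p\times S^{q-1}$. Then $M=(S^p\times B^q)\cup(B^p\times S^q)$, which is $S^p\times S^q$ minus an open ball.

\subsection{Dirichlet-to-Neumann operators}
Let $\la\cdot,\cdot\ra$ be the $L^2$ product for the uniform probability measure on $S^{n-1}$. The invariant functions have an orthonormal basis $e_0=1,e_1,e_2,\dots$, where $e_l$ is a spherical harmonic of degree $2l$ and a Jacobi polynomial of degree $l$ in $\cos2s$, with positive leading coefficient. Write $c_l(\phi)=\la\phi,e_l\ra$.

For $l\ge1$ let $u_l(y)e_l$ be a nonzero solution of $Lf=0$ that is bounded as $y\to-\infty$, and set
\[
\Lambda^E_l=\frac{u_l'}{u_l}(b),\qquad \Lambda^D_l=\frac{u_l'}{u_l}(-b).
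\]
Let $\Lambda^E$ and $\Lambda^D$ be the operators that multiply $e_l$ by these numbers for $l\ge1$ and annihilate constants.

\begin{lemma}\label{dtn}
The function $u_l$ has no zeros. For $\Lambda=\Lambda^E$ or $\Lambda^D$ we have, uniformly in $b$,
\[
\Lambda_l\ge 2l-1,\qquad \Lambda_l=2l+O(1),\qquad \Lambda_{l+1}-\Lambda_l=2+O(1/l).
\]
\end{lemma}

\begin{proof}
Put $k=2l$. The function $R=u_l'/u_l$ tends to $k$ at $-\infty$ and satisfies
\[
R'=k(k+n-2)-n\lambda^2+(n-2)TR-R^2 .
\]
Where $R=k-1$, the right side is at least $2k-3>0$. Hence $R>k-1$ everywhere and $u_l$ does not vanish. Next, $P=R-\frac{n-2}2T$ tends to $K=k+\frac{n-2}{2}$ at $-\infty$ and satisfies $P'=K^2-P^2-\frac{n(n+2)}4\lambda^2$. By comparison, $(K^2-\frac{n(n+2)}4)^{1/2}\le P\le K$. Therefore $R=2l+\frac{n-2}2(1+T)+O(1/l)$.
\end{proof}

We shall use the smooth vector field $Z=\sin s\cos s\,\partial_s$ on $S^{n-1}$. Its divergence
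\[
\dv Z=q\cos^2s-p\sin^2s=\tfrac{q-p}2+\tfrac n2\cos 2s
\]
is a multiple of $e_1$.

\begin{lemma}\label{comm}
There is a sequence $\epsilon_l\to0$, independent of $b$, such that for $\Lambda=\Lambda^E$ or $\Lambda^D$ and every invariant $\phi\in H^1(S^{n-1})$,
\[
\la\Lambda\phi,Z\phi\ra\ge-\sum_{l\ge1}\Big(\frac{q-1}2+\epsilon_l\Big)\Lambda_l\,c_l(\phi)^2 .
\]
\end{lemma}

\begin{proof}
With $z=\cos2s$ we have $Z=(z^2-1)\partial_z$. The Jacobi polynomials satisfy $ze_l=a_{l+1}e_{l+1}+d_le_l+a_le_{l-1}$, where $a_l\to\frac12$ and $d_l\to0$. Since $Z$ raises degrees by at most one and $Z+Z^*=-\dv Z$, its matrix is tridiagonal. Comparing leading coefficients gives the first of the following entries, and the formula for $Z+Z^*$ gives the others:
\begin{gather*}
\la Ze_l,e_{l+1}\ra=la_{l+1},\qquad \la Ze_{l+1},e_l\ra=-(l+\tfrac n2)a_{l+1},\\
\la Ze_l,e_l\ra=-\tfrac14(q-p+nd_l).
\end{gather*}
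Thus $\la\Lambda\phi,Z\phi\ra$ equals
\[
-\sum_{l\ge1}\tfrac14(q-p+nd_l)\Lambda_lc_l^2+\sum_{l\ge1}a_{l+1}\big(l(\Lambda_{l+1}-\Lambda_l)-\tfrac n2\Lambda_l\big)c_lc_{l+1}.
\]
By Lemma \ref{dtn}, the coefficient of $c_lc_{l+1}$ is $-(\frac{n-2}4+o(1))\Lambda_l$. Now use $2|c_lc_{l+1}|\le c_l^2+c_{l+1}^2$ and $\frac{q-p}4+\frac{n-2}4=\frac{q-1}2$.
\end{proof}

\section{Jacobi fields on the branched sphere}\label{sec3}

The Jacobi field that we need exists only for special $(b,\alpha)$, so we first allow two error terms. Fix a nonzero smooth function $\chi(y)\ge0$ supported in $(2,3)$. Let $\chi_\pm$ equal $\chi$ on $D_\pm$ and zero on the rest of $M$. For $\sigma=(\sigma_+,\sigma_-)\in\R^2$ write $\sigma\cdot\chi=\sigma_+\chi_++\sigma_-\chi_-$.

\begin{definition}
A pair $(f,\sigma)$ is \emph{admissible} if $f$ is an invariant function on $M$, smooth away from $N$ and smooth in $\zeta$ near $N$, such that
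\[
Lf=\sigma\cdot\chi\ \text{ on }M\setminus N,\qquad f=0\ \text{ on }\partial M,\qquad f=\beta\im\zeta^2+O(|\zeta|^3)
\]
for some $\beta=\beta(f)\in\R$.
\end{definition}

For an admissible pair let $\phi=f|_{\partial E}$. The boundary value of $f|_{D_\pm}$ is $\phi_\pm=\phi\,1_{I_\pm}$, and we put $m_\pm=\la\phi_\pm,1\ra$. By \eqref{zeta}, $|\nabla f|\le C|w|^{-1/3}$ near $N$. Hence $\phi_\pm\in H^1(S^{n-1})$, and on each cap $\partial_yf$ attains its boundary value in $L^2$. Separation of variables gives
\begin{align*}
\partial_yf&=\Lambda^E\phi+\kappa(m_++m_-)&&\text{on }\partial E,\\
\partial_yf&=-\Lambda^D\phi_\pm+\kappa m_\pm-c\,\sigma_\pm&&\text{on }\partial D_\pm,
\end{align*}
where the constant terms come from Green's formula with the Jacobi field $T$, and
\[
\kappa=\frac{T'(b)}{T(b)}=\frac1{\sinh b\cosh b},\qquad c=\frac{\int\chi T\lambda^n\,dy}{\lambda(b)^{n-2}T(b)}>0 .
\]
The derivatives agree where the caps are glued. Therefore
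\begin{equation}\label{match}
\Lambda^E\phi+\Lambda^D\phi_\pm=j_\pm\ \text{ on }I_\pm,\qquad\text{where } j_\pm:=-\kappa m_\mp-c\,\sigma_\pm .
\end{equation}

\subsection{Monotonicity}

\begin{lemma}\label{mono}
Let $(f,\sigma)$ be admissible.
\begin{itemize}
\item[(i)] If $\beta=0$, then $f=0$ and $\sigma=0$.
\item[(ii)] If $\beta>0$, then $\pm\phi>0$ on $I_\pm\setminus N$. In particular $m_+>0>m_-$.
\item[(iii)] If $\beta>0$ and $\sigma=0$, then $f|_{D_+}>f|_{D_-}$ on $D\setminus N$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $\beta\ge0$. Differentiating $f$ along the rotation of the $(x_1,x_1')$-plane gives the function $u=\xi_1\xi_1'\,\partial_sf$. It is smooth and satisfies $Lu=0$ on $M\setminus N$, and it vanishes on $\partial M\setminus N$ and where $x_1x_1'=0$. Near $N$,
\[
\partial_sf=\frac{2\beta}{3\delta}\im\frac1\zeta+O(1),
\]
which is bounded above. Let $U=\{x_1>0,\ x_1'>0\}\subset M$, and let $v$ equal $\max(u,0)$ on $U$ and zero elsewhere. Then $v$ is bounded.

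On $U$ the function $x_1x_1'$ is positive and is annihilated by $\Delta+2(n+1)$. So $\int|\nabla\psi|^2\ge2(n+1)\int\psi^2$ for every Lipschitz $\psi$ that vanishes outside $U$, on $\partial M$ and near $N$. Take $\psi=\eta v$, with $\eta$ a cutoff function vanishing near $N$. Using $Lu=0$ we obtain
\[
(n+2)\int\eta^2v^2\le\int\big(|\nabla(\eta v)|^2-n\eta^2v^2\big)=\int v^2|\nabla\eta|^2 .
\]
As $N$ has codimension two, logarithmic cutoffs $\eta\to1$ make the right side tend to zero. Hence $v=0$, that is, $\partial_sf\le0$.

If $\beta=0$, the same holds for $-f$. So $\phi$ is constant, and $\phi=0$ because it vanishes on $N$. Then \eqref{match} gives $\sigma=0$. Since $T(b)\neq0$ and the $u_l$ have no zeros, $f=0$ on each cap. This proves (i).

If $\beta>0$, then $u\not\equiv0$, and the strong maximum principle gives $u<0$ on the connected set $U\setminus\partial M$. So $\phi$ is strictly decreasing in $s$, which proves (ii). If moreover $\sigma=0$, then $f|_{D_+}-f|_{D_-}$ is a Jacobi field on $D$ with boundary value $|\phi|$. The maximum principle holds for $L$ on $D$ because $T>0$ there, and (iii) follows.
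\end{proof}

\subsection{The degree of the error terms}
Let $(f,\sigma)$ be admissible with $\beta>0$. By \eqref{match},
\[
\mathcal E:=\la\Lambda^E\phi,\phi\ra+\la\Lambda^D\phi_+,\phi_+\ra+\la\Lambda^D\phi_-,\phi_-\ra=j_+m_++j_-m_- ,
\]
and $\mathcal E>0$. We measure $\sigma$ by the two quantities
\begin{equation}\label{F}
\begin{aligned}
F_1&:=\mathcal E-2\kappa\, m_+|m_-|=-c(m_+\sigma_++m_-\sigma_-),\\
F_2&:=j_+m_+-j_-m_-=-c(m_+\sigma_+-m_-\sigma_-).
\end{aligned}
\end{equation}
Pairing \eqref{match} with a fixed smooth function of mean one supported in $I_\pm$, and using Lemma \ref{dtn}, we get
\begin{equation}\label{j}
|j_\pm|\le C\mathcal E^{1/2}.
\end{equation}
Here $C$ is independent of $b$, and for each sign it depends on $\alpha$ only through a lower bound for the measure $|I_\pm|$.

\begin{lemma}\label{signs}
There are $0<b_1<1$ and $0<\alpha_1<\alpha_2<\pi/2$ such that every admissible pair with $\beta>0$ satisfies:
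\begin{itemize}
\item[(i)] $F_1>0$ if $b=1$;
\item[(ii)] $F_2<0$ if $\alpha=\alpha_1$, and $F_2>0$ if $\alpha=\alpha_2$;
\item[(iii)] $F_1<0$ if $b=b_1$, $\alpha_1\le\alpha\le\alpha_2$ and $F_2=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\Lambda^D_l\ge1$ and $m_\pm^2\le|I_\pm|\,\|\phi_\pm\|^2$. Hence
\begin{equation}\label{var}
\mathcal E\ge\sum_\pm\big(\|\phi_\pm\|^2-m_\pm^2\big)\ge\frac{|I_-|}{|I_+|}m_+^2+\frac{|I_+|}{|I_-|}m_-^2\ge2m_+|m_-| .
\end{equation}
Since $\kappa<1$ at $b=1$, this gives $F_1>0$.

(ii) We claim that $F_2<0$ for all small $\alpha$, uniformly in $b\in(0,1]$. Otherwise there is a sequence of pairs with $\alpha\to0$, $\mathcal E=1$ and $F_2\ge0$. Along it $j_+m_+\ge\frac12$.

We first show that, along a subsequence,
\begin{equation}\label{weak}
c_l(\phi_\pm)\to0\quad\text{for every }l\ge1 .
\end{equation}
For $\phi_+$ this holds because $\|\phi_+\|_{L^1}=m_+\to0$ by \eqref{var}. By Lemma \ref{dtn} and \eqref{j} we may assume that $\phi_--m_-$ converges weakly in $H^{1/2}$ to some $\psi$, that $j_-\to j$, and that $\Lambda^E_l+\Lambda_l^D\to\mu_l\in[2,Cl]$. Passing to the limit in \eqref{match} on $I_-$ gives
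\[
\sum_{l\ge1}\mu_l\,c_l(\psi)c_l(\eta)=j\,c_0(\eta)
\]
for all smooth invariant $\eta$ vanishing near $\{s=0\}$. This set is a submanifold of positive codimension, so such $\eta$ are dense among the invariant functions in $H^{1/2}$. Taking $\eta=\psi$, which has mean zero, we find $\psi=0$. This proves \eqref{weak}.

Now pair \eqref{match} with $Z\phi_\pm$, which lies in $L^2$ and is supported in $I_\pm$, and add:
\[
\la\Lambda^E\phi,Z\phi\ra+\sum_\pm\la\Lambda^D\phi_\pm,Z\phi_\pm\ra=-j_+\la\dv Z,\phi_+\ra-j_-\la\dv Z,\phi_-\ra .
\]
By Lemma \ref{comm} and \eqref{weak}, the left side is at least $-\frac{q-1}2-o(1)$. On the right, the last term is a constant multiple of $j_-c_1(\phi_-)$ and tends to zero. Also $\phi_+\ge0$ and $\dv Z=q+o(1)$ on $I_+$. So the right side is
\[
-(q+o(1))j_+m_++o(1)\le-\frac q2+o(1).
\]
This contradiction proves the claim. The substitution $p\leftrightarrow q$, $s\mapsto\frac\pi2-s$, $\zeta\mapsto-\bar\zeta$, $f\mapsto-f$ preserves $\beta$ and reverses the sign of $F_2$. Hence $F_2>0$ for $\alpha$ near $\pi/2$.

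(iii) Let $\alpha\in[\alpha_1,\alpha_2]$ and $F_2=0$. Then $\mathcal E/2=j_\pm m_\pm\le C\mathcal E^{1/2}|m_\pm|$ for both signs, so $\mathcal E\le4C^2m_+|m_-|$. Since $\kappa\to\infty$ as $b\to0$, we can choose $b_1$ with $\kappa>2C^2$.
\end{proof}

From now on $\mathcal R=[b_1,1]\times[\alpha_1,\alpha_2]$.

\begin{proposition}\label{degree}
Suppose that for each $(b,\alpha)\in\mathcal R$ we are given an admissible pair with $\beta>0$, and that $\sigma$ and $m_\pm$ are continuous on $\mathcal R$. Then $\sigma$ does not vanish on $\partial\mathcal R$, and its winding number along $\partial\mathcal R$ is $\pm1$.
\end{proposition}

\begin{proof}
Traverse the sides $\alpha=\alpha_1$, $b=1$, $\alpha=\alpha_2$, $b=b_1$ in this order. By Lemma \ref{signs}, $F_1+iF_2$ lies successively in the lower half-plane, the right half-plane, the upper half-plane and $\mathbb C\setminus[0,\infty)$. So it winds once around the origin. By \eqref{F} and Lemma \ref{mono}(ii), $(F_1,F_2)$ is obtained from $\sigma$ by a matrix that is continuous and invertible on $\mathcal R$.
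\end{proof}

\section{Resolution of the branch locus}\label{sec4}

An invariant hypersurface is determined by its profile surface in the orbit space with coordinates $Y=(s,y,t)$, which we also write as $Y=(w,t)$. Up to a constant, the orbits have volume $V=(e^t\lambda)^{n-2}\cos^{p-1}s\,\sin^{q-1}s$. Give the orbit space the metric
\[
\hat g=Ve^{2t}\big(\lambda^2(ds^2+dy^2)+dt^2\big).
\]
The hypersurface has mean curvature $n$ exactly when its profile has $\hat g$-mean curvature $nV^{-1/2}$. For a conformal parametrization by $\zeta=\zeta_1+i\zeta_2$, this is the system
\begin{equation}\label{H}
\hat\nabla_1\partial_1Y+\hat\nabla_2\partial_2Y=-nV^{-1/2}\,\partial_1Y\times\partial_2Y .
\end{equation}
The cross product is that of $\hat g$, with $(\partial_s,\partial_y,\partial_t)$ positively oriented.

Let $\mathcal B$ be the real Banach space of functions that are holomorphic in the unit disk $\D$, of class $C^{0,1/2}$ on $\overline\D$, and real on $[-1,1]$. For $B\in\mathcal B$ we prescribe $Y(0)=(\alpha,b,0)$ and, for real $\zeta$,
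\begin{equation}\label{data}
\partial_1Y=3\delta\,(\zeta^2+B^2,\,0,\,0),\qquad \partial_2Y=3\delta\,(0,\ \zeta^2-B^2,\ 2\lambda(b)\zeta B).
\end{equation}
So the real axis is mapped into the profile of $\Gamma$, and the conormal makes the angle
\begin{equation}\label{angle}
\theta=2\arg(\zeta+iB(\zeta))
\end{equation}
with $\partial_y$. The next result is proved in Appendix \ref{secA}.

\begin{proposition}\label{local}
Let $\delta$ be sufficiently small. For $(b,\alpha)\in\mathcal R$ and $\|B\|<1$, the problem \eqref{H}, \eqref{data} has a weakly conformal solution $Y_B=(w_B,t_B)$ on $\overline\D$ with the following properties.
\begin{itemize}
\item[(i)] $Y_B$ depends smoothly on $(B,b,\alpha)$ in $C^{1,1/2}(\overline\D)$, and in every $C^k$ on compact subsets of $\D$. Moreover $Y_0=(\delta\zeta^3,0)$.
\item[(ii)] The function $f_B=\frac d{d\tau}t_{\tau B}|_{\tau=0}$ vanishes on the real axis and satisfies $Lf_B=0$ for $\zeta\ne0$. With $C$ independent of $\delta$,
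\begin{gather*}
f_B=3\delta\lambda(b)B(0)\im\zeta^2+O(|\zeta|^3),\\
\Big\|f_B-6\delta\lambda(b)\im\int_0^\zeta zB(z)\,dz\Big\|_{C^{1,1/2}}\le C\delta^2\|B\| .
\end{gather*}
\item[(iii)] Suppose that $B_j(0)=\eps_j>0$, $\|B_j\|=O(\eps_j)$, $\eps_j\le\rho_j\to0$ and $\eps_j/\rho_j\to e$. Then, in $C^1(\overline\D)$,
\[
\Big(\frac{w_{B_j}(\rho_j\zeta)}{\delta\rho_j^3},\ \frac{t_{B_j}(\rho_j\zeta)}{3\delta\lambda(b)\eps_j\rho_j^2}\Big)\longrightarrow\Psi_e(\zeta):=\big(\zeta^3+3e^2\bar\zeta,\ \im\zeta^2\big),
\]
uniformly for $(b,\alpha)\in\mathcal R$.
\end{itemize}
\end{proposition}

For $e>0$ the map $\Psi_e$ is an affine image of Enneper's surface.

\begin{lemma}\label{enneper}
For every $e\ge0$, the map $\Psi_e$ is injective on $\{\im\zeta\ge0\}$. It is an immersion there, except at $\zeta=0$ when $e=0$.
\end{lemma}

\begin{proof}
On a level curve $\zeta_1\zeta_2=k\ne0$ of the last component, $\zeta_1$ ranges over a half-line. There $\re(\zeta^3+3e^2\bar\zeta)=\zeta_1^3-3k^2/\zeta_1+3e^2\zeta_1$ has positive derivative. The zero level consists of the real axis and the positive imaginary axis, where the first component is $\zeta_1^3+3e^2\zeta_1$ and $-i(\zeta_2^3+3e^2\zeta_2)$ respectively. Both claims follow, since $d(\im\zeta^2)\ne0$ for $\zeta\neq0$ and $d\Psi_e(0)=(3e^2d\bar\zeta,0)$.
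\end{proof}

\section{Proof of the main theorem}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\delta$ small. In particular we require, for all $(b,\alpha)\in\mathcal R$, that $0<s<\pi/2$, $y<2$ and $T>T(b)/2$ on $\{|w|\le2\delta\}$. There $T-T(b)/2$ is a positive strict supersolution of $L$. Consequently:
\begin{itemize}
\item[$(*)$] On domains lying over $\{|w|\le2\delta\}$, the maximum principle holds for $L$, and for every operator in $(s,y)$ whose coefficients are uniformly close enough to those of $L$.
\end{itemize}

\textbf{Part 1: The gluing equations.}
Choose a smooth function $h:\R\to[0,\frac14]$ that is positive exactly on $(-\frac14,\frac14)$, and let
\[
\Omega=M\setminus\{0\le\im\zeta<h(\re\zeta)\}.
\]
This is a compact manifold with smooth boundary, disjoint from $N$. Let $\Upsilon$ be the semicircle $\{|\zeta|=1,\ \im\zeta\ge0\}$, and fix $r_0>0$ such that $\Omega$ misses $\{|\zeta|\le2r_0\}$.

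For small $B$, let $\Theta_B$ be the branch of $(w_B/\delta)^{1/3}$ close to $\zeta$ on $\{r_0\le|\zeta|\le1\}$. It is $C^{1,1/2}$-close to the identity and maps real points to real points, so it is an embedding that preserves the upper half-plane. On this annulus $Y_B$ is therefore the graph $t=u_B$ of $u_B=t_B\circ\Theta_B^{-1}$. The function $u_B$ vanishes on the real axis, and on $\Omega\cap\{|\zeta|\le\frac34\}$ it depends smoothly on $B$ in every $C^k$.

Let $\eta$ be a cutoff function equal to $1$ for $|\zeta|\le\frac12$ and supported in $\{|\zeta|<\frac34\}$. For a function $u$ on $\Omega$, let $\mathcal H(u)$ be $n$ minus the mean curvature of the radial graph $e^u\pi$. Then $\mathcal H(0)=0$ and $\mathcal H'(0)=L$. Define
\[
\mathcal F(B,v,\sigma)=\Big(\mathcal H(v+\eta u_B)-\sigma\cdot\chi,\ \ (t_B-v\circ\Theta_B)|_\Upsilon,\ \ B(0)\Big)
\]
near the origin, as a map
\[
\mathcal B\times C^{4,1/2}_0(\Omega)\times\R^2\longrightarrow C^{2,1/2}(\Omega)\times C^{1,1/2}_0(\Upsilon)\times\R .
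\]
Functions on $\Omega$ are invariant, and the subscript $0$ means zero boundary values. The extra derivatives of $v$ make the composition $v\circ\Theta_B$ continuously differentiable, so $\mathcal F$ is $C^1$.

Locally in $(b,\alpha)$, we identify the domains $\Omega$ by a smooth family of equivariant diffeomorphisms that are translations in $(s,y)$ on $\{|w|\le2\delta\}$. Then $\mathcal F$ and its differential are jointly continuous in the unknowns and the parameters.

\textbf{Part 2: The linearization is invertible.}
With $u=v+\eta f_B$,
\[
\mathcal F'(0)(B,v,\sigma)=\big(Lu-\sigma\cdot\chi,\ (f_B-u)|_\Upsilon,\ B(0)\big).
\]
The operator $v\mapsto Lv$ is Fredholm of index $0$. By odd reflection and Privalov's theorem, $\Phi\mapsto\im\Phi|_\Upsilon$ is an isomorphism onto $C_0^{1,1/2}(\Upsilon)$ from the holomorphic functions $\Phi\in C^{1,1/2}(\overline\D)$ that are real on the real axis and vanish at $0$. Among them, the functions $\int_0^\zeta zB\,dz$ are those with $\Phi'(0)=0$. By Proposition \ref{local}(ii), $B\mapsto f_B|_\Upsilon$ is therefore injective of index $-1$ for small $\delta$. The terms $L(\eta f_B)$ and $v|_\Upsilon$ are compact. Counting the two unknowns $\sigma_\pm$ and the last equation, we see that $\mathcal F'(0)$ has index $-1+2-1=0$.

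Suppose that the first two components of $\mathcal F'(0)(B,v,\sigma)$ vanish. Then $u-f_B$ is a Jacobi field on $\Omega\cap\{|\zeta|\le1\}$ with zero boundary values, and it vanishes by $(*)$. So $u$ and $f_B$ fit together to a function $f$ on $M$, and $(f,\sigma)$ is admissible with $\beta=3\delta\lambda(b)B(0)$. If also $B(0)=0$, Lemma \ref{mono}(i) gives $f=0$ and $\sigma=0$, and hence $B=0$ and $v=0$. Thus $\mathcal F'(0)$ is invertible for every $(b,\alpha)\in\mathcal R$.

The preimage of $(0,0,1)$ now yields admissible pairs $(\dot f,\dot\sigma)$ with $\beta>0$, depending continuously on $(b,\alpha)$. By Proposition \ref{degree}, $\dot\sigma$ has nonzero winding number along $\partial\mathcal R$.

\textbf{Part 3: Solving the equations.}
By the implicit function theorem, for small $\eps>0$ the equation $\mathcal F=(0,0,\eps)$ has a unique small solution $(B,v,\sigma)$. It is continuous in $(b,\alpha)\in\mathcal R$ and equals $\eps\mathcal F'(0)^{-1}(0,0,1)+o(\eps)$ uniformly. In particular $\sigma/\eps\to\dot\sigma$ uniformly, so $\sigma$ vanishes at some point $(b_\eps,\alpha_\eps)\in\mathcal R$. We fix these parameters.

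The graph of $u=v+\eta u_B$ over $\Omega$ has mean curvature $n$. On the part of $\Omega$ enclosed by $\Theta_B(\Upsilon)$, the functions $u$ and $u_B$ solve the same quasilinear equation and have the same boundary values. Moreover $u$ is small in $C^2$ and $u_B$ is small in $C^1$. Their difference therefore satisfies a linear equation as in $(*)$, and $u=u_B$ there.

Hence the graph of $u$, and the invariant hypersurface whose profile is $Y_B$ restricted to the upper half-disk, fit together. Interpolating between $\Theta_B$ and the identity, we parametrize their union by a smooth equivariant map $X_\eps:M\to\R^{n+1}$. It is given by $Y_B$ for $|\zeta|\le r_0$, and $X_\eps-\pi\to0$ in $C^1$. It maps $\partial M$ diffeomorphically onto $\Gamma$, because $\zeta^2+B^2>0$ on the real axis.

\textbf{Part 4: Embeddedness.}
Suppose that $X_\eps$ is not an embedding along a sequence $\eps\to0$. Then there are points $P_\eps\ne P'_\eps$ with the same image, or points $P_\eps=P_\eps'$ at which $dX_\eps$ is not injective. We may assume that the parameters converge and that $P_\eps\to P$ and $P_\eps'\to P'$. At the limit parameters $\dot\sigma=0$, and $\pi(P)=\pi(P')$.

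Assume first that $P\notin N$, so that $P'\notin N$ as well. Near $P$ and $P'$ the hypersurface is the radial graph of a function $\eps\dot f+o(\eps)$. It follows that $P\ne P'$ and $\dot f(P)=\dot f(P')$. But two distinct points with the same projection are the two copies, in $D_+$ and $D_-$, of a point of $D\setminus N$. This contradicts Lemma \ref{mono}(iii).

Assume now that $P,P'\in N$. The orbits near $N$ are principal, so the failure occurs already for the profile $Y_B$, at points $\zeta_\eps,\zeta_\eps'\to0$. Put $\rho=\max(\eps,|\zeta_\eps|,|\zeta'_\eps|)$. Along a subsequence, $(\eps,\zeta_\eps,\zeta_\eps')/\rho\to(e,z,z')$ with $\max(e,|z|,|z'|)=1$. Proposition \ref{local}(iii) gives $\Psi_e(z)=\Psi_e(z')$. By Lemma \ref{enneper}, $z=z'$. Hence $(e,z)\neq(0,0)$, and $\Psi_e$ is an immersion at $z$. By $C^1$ convergence, the rescaled maps are eventually embeddings on a fixed neighborhood of $z$. This is again a contradiction.

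\textbf{Part 5: Conclusion.}
For small $\eps$, $X_\eps(M)$ is a compact embedded invariant hypersurface of mean curvature $n$ bounded by $\Gamma$. It is smooth up to the boundary, and its topology was found in Section \ref{sec2}. By \eqref{data} and \eqref{angle},
\[
\frac{d\theta}{ds}=-\frac2{3\delta\eps^3}\quad\text{at }\zeta=0 .
\]
So the contact angle is not constant, and the second fundamental form is unbounded as $\eps\to0$. The radius $\sech b_\eps$ of $\Gamma$ lies in $[\sech1,1]$. After rescaling and translating to a fixed boundary, we obtain infinitely many non-congruent examples.
\end{proof}

\begin{remark}
By \eqref{angle}, the conormal makes almost a full turn around $\Gamma$ as $s$ passes $\alpha$. So the examples meet the exterior of $\Gamma$ in its hyperplane, and they are tangent to that hyperplane at some boundary points, as \cite{Ko} and \cite{EBMR} require.
\end{remark}

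\section{Symmetry breaking for general groups}\label{sec6}

For the other groups we use bifurcation from thin tubes. This mechanism is known for closed CMC hypersurfaces; see \cite{MP,BP}. Let $G\subset SO(n+1)$ be compact and connected. For a compact $G$-invariant hypersurface $\Sigma$, let $\mu(\Sigma)$ be the lowest Dirichlet eigenvalue of $-\Delta-|A|^2$ on the functions with mean zero on every orbit.

\begin{lemma}\label{bif}
Let $\Sigma_\tau$, $0\le\tau\le1$, be a smooth family of compact connected $G$-invariant domains in an embedded two-sided hypersurface of constant mean curvature $H$, with $\Sigma_\tau\subset\operatorname{Int}\Sigma_{\tau'}$ for $\tau<\tau'$. Suppose that $\mu(\Sigma_0)>0>\mu(\Sigma_1)$. Then there is an embedded hypersurface of mean curvature $H$, diffeomorphic to $\Sigma_0$, which has $G$-invariant boundary and is not $G$-invariant.
\end{lemma}

\begin{proof}
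Dirichlet eigenvalues decrease strictly with $\tau$. Let $\mu(\Sigma_{\tau_0})=0$, and let $\mathcal V$ be the corresponding eigenspace. Let $\mathcal N$ be the finite-dimensional space of conormal derivatives of the $G$-invariant Jacobi fields on $\Sigma_{\tau_0}$ that vanish on the boundary. Identify the $\Sigma_\tau$ with $\Sigma_{\tau_0}$ equivariantly. On
\[
\{u\in C^{2,1/2}(\Sigma_{\tau_0}):\ u|_{\partial\Sigma_{\tau_0}}\in\mathcal N\}
\]
consider the functional $J_\tau(u)=\text{area}-H\cdot\text{volume}$ of the normal graph of $u$ over $\Sigma_\tau$. The function $u=0$ is critical for all $\tau$. Every small critical point gives an embedded hypersurface of mean curvature $H$ with $G$-invariant boundary.

At $(\tau_0,0)$ the linearized Euler--Lagrange operator is symmetric and Fredholm of index zero. Its kernel consists of the Jacobi fields with boundary value in $\mathcal N$ and conormal derivative orthogonal to $\mathcal N$. For such a field, Green's formula shows that the boundary value is orthogonal to $\mathcal N$, hence zero. If the field is $G$-invariant, its conormal derivative then lies in $\mathcal N$, so it is zero too, and the field vanishes by unique continuation. The kernel is preserved by averaging over $G$, so it equals $\mathcal V$.

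Lyapunov--Schmidt reduction gives a smooth family of functions near $0\in\mathcal V$, all critical at $0$. By the monotonicity of eigenvalues, their Hessian at $0$ is positive definite for $\tau<\tau_0$ and negative definite for $\tau>\tau_0$, with $\tau$ near $\tau_0$. If $0$ were the only critical point in a fixed ball for all such $\tau$, its critical groups would be independent of $\tau$ \cite[Chapter I, \S5]{Ch}. This is impossible, since they distinguish a minimum from a maximum. Hence there are arbitrarily small critical points with nonzero component in $\mathcal V$. They are not $G$-invariant, and neither are their graphs.
\end{proof}

Let $O=G\cdot x$ be an orbit of positive dimension, and let $W=(T_xO)^\perp$. This linear subspace contains $x$, and the isotropy group $G_x$ acts on it.

\begin{lemma}\label{tube}
Let $P\subset W$ be a compact connected embedded hypersurface with boundary which, together with its unit normal, is $G_x$-invariant. Suppose that $P$ has constant mean curvature $H$ and no nonzero Dirichlet Jacobi fields. Then for small $\eps>0$ there are $G_x$-invariant normal graphs $P^\eps\to P$ such that
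\[
\Sigma^\eps=G\cdot(x+\eps P^\eps)
\]
is embedded with mean curvature $H/\eps$.

If the Jacobi operator of a smooth connected $G_x$-invariant domain $P'\subset P$ has nonzero first Dirichlet eigenvalue, then for small $\eps$ the number $\mu$ of the corresponding domain in $\Sigma^\eps$ has the same sign.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be an $\operatorname{Ad}(G_x)$-invariant complement of the isotropy algebra. Consider the hypersurface $(a,z)\mapsto\exp(a)(x+\eps z)$, where $a\in\mathfrak m$ and $z$ lies in the normal graph of a function $u$ on $P$. Along $a=0$, the tangent directions $\mathfrak m(x+\eps z)$ converge to $T_xO=W^\perp$, and the components of the second fundamental form that involve them stay bounded. So $\eps$ times the mean curvature along $a=0$ is a smooth function of $\eps$ and the $2$-jet of $u$. At $\eps=0$ it is the mean curvature of the graph in $W$. The implicit function theorem, with $u=0$ on $\partial P$, gives $P^\eps$, which is $G_x$-invariant by uniqueness. The slice theorem shows that $\Sigma^\eps$ is embedded.

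Rescale $\Sigma^\eps$ by $1/\eps$. It fibers over $O$ with fiber $P^\eps$. Its function $|A|^2$ converges uniformly to that of $P$, and its volume element is a constant times $1+o(1)$ times the product one. If the first eigenvalue of $P'$ is positive, integration along the fibers gives $\mu>0$. If it is negative, multiply the $G$-invariant extension of the first eigenfunction by the pullback of a fixed nonzero function of mean zero on $O$. The second factor has gradient $O(\eps)$, so this test function gives $\mu<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmG}]
Suppose first that some orbit satisfies $1\le\dim O\le n-2$, so that $\dim W\ge3$. Let $P_\tau$ be an increasing family of caps of the unit sphere of $W$ with axis $\R x$, where $P_0$ is smaller and $P_1$ is larger than a hemisphere. By domain monotonicity, the first eigenvalue of $P_0$ is positive, while the first eigenvalue of $P_1$ is negative and its second is positive. Apply Lemma \ref{tube} to $P=P_1$, and then Lemma \ref{bif}. The resulting boundary is connected because $G$ and $\partial P_\tau$ are.

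If $G$ has cohomogeneity at least three, a principal orbit has the required dimension. If $G$ has cohomogeneity two and $g\ge2$, a focal orbit does. There remains cohomogeneity two with $g=1$. Then $G$ fixes a line pointwise and is transitive on a round $(n-1)$-sphere around it. A $G$-invariant hypersurface bounded by this sphere has constant contact angle, so Theorem \ref{main} provides the example.
\end{proof}

\section{Further discussion on minimal hypersurfaces}\label{sec7}

\begin{proof}[Proof of Theorem \ref{thmM}]
(i) Take a principal orbit. Then $G_x$ acts trivially on $W$, and $d=\dim W\ge3$. The product of a helicoid with $\R^{d-3}$ is an unstable embedded minimal hypersurface of $W$, diffeomorphic to $\R^{d-1}$. Let $P_\tau$ be concentric coordinate balls in it, with $P_0$ strictly stable and $P_1$ unstable. After enlarging $P_1$ slightly if necessary, it has no Dirichlet Jacobi fields. Lemmas \ref{tube} and \ref{bif} apply with $H=0$.

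(ii) We use a complete invariant minimal hypersurface asymptotic to the cone. It is well known \cite{FK,Wa}, and we recall its construction. Apply Lemma \ref{tube} at a focal orbit, with $P$ the unit ball of $W\cap x^\perp$. This gives a smooth invariant minimal hypersurface. In polar coordinates $(r,\varphi)$, $0\le\varphi\le\pi/g$, on the orbit space, its profile curve leaves $\{\varphi=0\}$ orthogonally. Continue it by the profile equations
\[
r'=\cos\psi,\qquad r\varphi'=\sin\psi,\qquad r\psi'=-n\sin\psi+\frac{v_\varphi}{v}\cos\psi,
\]
where $v=\sin^{m_1}\frac{g\varphi}2\cos^{m_2}\frac{g\varphi}2$. They imply $r(v\cos\psi)'=nv\sin^2\psi$. So $v\cos\psi$, which starts from zero, is positive and nondecreasing. Hence $r$ increases to infinity. By LaSalle's invariance principle $(\varphi,\psi)\to(\varphi_*,0)$, where the critical point $\varphi_*$ of $v$ corresponds to the minimal orbit $O_*\subset S^n$. The resulting hypersurface $\Sigma$ is embedded, and its blow-downs converge smoothly away from the origin to the cone over $O_*$.

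The domains $\Sigma\cap\{r\le\rho\}$ are bounded by principal orbits, and they are strictly stable when $\rho$ is close to $\min r$. Let $\ell$ be a nonzero linear function restricted to $S^n$. It has mean zero on every orbit, since $G$ fixes no nonzero vector. On $O_*$ we have $\Delta\ell=-(n-1)\ell$ and $|A|^2=(g-1)(n-1)$. So the second variation of the cone in the direction $u(r)\ell$ is a positive multiple of
\[
\int_0^\infty\Big(u'^2-\frac{(g-2)(n-1)}{r^2}u^2\Big)r^{n-1}\,dr .
\]
The hypothesis $n+1<4(g-1)$ is equivalent to $(g-2)(n-1)>(n-2)^2/4$. By the sharpness of Hardy's inequality, the integral is negative for some $u\in C_c^\infty(0,\infty)$. Hence $\mu(\Sigma\cap\{r\le\rho\})<0$ for large $\rho$, and Lemma \ref{bif} applies.
\end{proof}

The converse direction is a direct consequence of results of Schoen and of Hardt and Simon.

\begin{proposition}\label{pos}
Let $G$ have cohomogeneity two, and suppose that $g\le2$ or that the cone over $O_*$ is area-minimizing. Then every compact embedded minimal hypersurface $\Sigma$ with connected $G$-invariant boundary is $G$-invariant.
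\end{proposition}

\begin{proof}
The boundary is a principal orbit. If $g=1$, then $\Sigma$ is a flat ball. If $g=2$, the boundary is a product of two spheres. Consider a linear hyperplane that contains one of the two Euclidean factors. The boundary is a symmetric bigraph over it and lies on a convex cylinder orthogonal to it. By \cite[Theorem 1]{Sc}, $\Sigma$ is symmetric in this hyperplane. These reflections generate a group containing $G$.

Now let $g\ge3$. By \cite{HS}, each side of the minimizing cone is foliated by the dilates of a smooth minimizing hypersurface, which is unique up to dilation and hence $G$-invariant. So $\partial\Sigma$ lies in one leaf, the cone being counted as a leaf. Moreover, $\Sigma$ cannot touch the cone from one side at the origin, because every equator of $S^n$ meets both sides of $O_*$. By the maximum principle, $\Sigma$ lies in the leaf of its boundary. It is therefore $G$-invariant.
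\end{proof}

For $g\ge3$ the cone is minimizing exactly when $n+1\ge4g$ and $(g;m_1,m_2)\neq(4;1,6)$; see \cite{La,FK,Lw,Wa}. This leaves the five families listed in the introduction.

\appendix
\section{The Cauchy problem}\label{secA}

We use the classical method of treating $\zeta$ and $\bar\zeta$ as independent complex variables (see \cite{Ve}). It produces a solution on the whole disk on which the data are holomorphic.

\begin{proof}[Proof of Proposition \ref{local}]
Translate the coordinates so that $(\alpha,b,0)$ is the origin. The system \eqref{H} has the form
\[
Y_{\zeta\bar\zeta}=Q(Y)(Y_\zeta,Y_{\bar\zeta}),
\]
where $Q(Y)$ is bilinear and extends holomorphically to a neighborhood of $0\in\mathbb C^3$, uniformly over $\mathcal R$. The componentwise harmonic map $Y^*_B$ with the data \eqref{data} is
\begin{equation}\label{lin}
w^*_B=\delta\zeta^3+3\delta\,\overline{\int_0^\zeta B^2\,dz},\qquad t^*_B=6\delta\lambda(b)\im\int_0^\zeta zB\,dz .
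\end{equation}

Replace $(\zeta,\bar\zeta)$ by $(z,\tilde z)\in\D^2$ in the three real components. Let $\mathcal A^k$ be the space of holomorphic maps $\D^2\to\mathbb C^3$ of class $C^{k,1/2}$ on the closure. Integrating along segments, define
\[
(\mathcal TF)(z,\tilde z)=\int_{\tilde z}^z\int_a^{\tilde z}F(a,\tilde a)\,d\tilde a\,da .
\]
Then $\partial_z\mathcal TF=\int_z^{\tilde z}F(z,\tilde a)\,d\tilde a$ and $\partial_{\tilde z}\mathcal TF=\int_{\tilde z}^zF(a,\tilde z)\,da$. So $\mathcal T:\mathcal A^0\to\mathcal A^1$ is bounded, $\partial_z\partial_{\tilde z}\mathcal TF=F$, and $\mathcal TF$ vanishes with its gradient on the diagonal. The Cauchy problem becomes
\begin{equation}\label{fix}
Y=Y_B^*+\mathcal T\big[Q(Y)(Y_z,Y_{\tilde z})\big].
\end{equation}
We have $\|Y^*_B\|_{\mathcal A^1}\le C\delta$, and the last term is quadratic. For small $\delta$, the contraction principle gives a unique solution $Y_B$ of norm at most $2C\delta$. It is smooth in $(B,b,\alpha)$, and by uniqueness it is real on $\{\tilde z=\bar z\}$. The remainder $R_B=Y_B-Y_B^*$ and its derivative in $B$ are $O(\delta^2)$ in $\mathcal A^1$.

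By \eqref{H}, the function $\hat g(Y_\zeta,Y_\zeta)$ is holomorphic. It vanishes on the real axis by \eqref{data}, so $Y_B$ is weakly conformal. The map $Y_0^*=(\delta\zeta^3,0)$ is a branched conformal parametrization of the profile of $S^n$, so it solves \eqref{H} and $R_0=0$. This proves (i).

Let $|\cdot|_\rho$ be the supremum over $|z|,|\tilde z|\le\rho$, and suppose $\|B\|\le\rho\le1$. From \eqref{lin} and \eqref{fix},
\[
|dY_B|_\rho\le C\delta\rho^2+C\rho|dY_B|^2_\rho .
\]
Since $|dY_B|_\rho\le C\delta$, the last term can be absorbed, and $|dY_B|_\rho\le C\delta\rho^2$. Subtracting \eqref{fix} for $0$ from \eqref{fix} for $B$ now gives
\[
|dR_B|_\rho\le C\delta\rho^3\,|d(Y_B-Y_0)|_\rho\le C\delta\rho^3\big(\delta\|B\|\rho+|dR_B|_\rho\big).
\]
Therefore
\begin{equation}\label{rem}
|dR_B|_\rho\le C\delta^2\|B\|\rho^4\qquad\text{for }\|B\|\le\rho\le1 .
\end{equation}

The function $f_B$ is the normal variation of a family of hypersurfaces of mean curvature $n$ with boundary in $\Gamma$. So it is a Jacobi field that vanishes on the real axis. Its expansion at $0$ follows from \eqref{lin} and \eqref{rem}, and the norm estimate follows from the bound on the derivative of $R_B$. This proves (ii).

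For (iii), note that $B_j=\eps_j+O(\eps_j\rho_j)$ on $\{|\zeta|\le\rho_j\}$, and apply \eqref{rem} with $\rho$ a fixed multiple of $\rho_j$. On this disk,
\begin{align*}
dw_{B_j}&=\delta\,d(\zeta^3+3\eps_j^2\bar\zeta)+O(\rho_j^3),\\
dt_{B_j}&=3\delta\lambda(b)\eps_j\,d(\im\zeta^2)+O(\eps_j\rho_j^2).
\end{align*}
Both $w_{B_j}$ and $t_{B_j}$ vanish at $0$, and the convergence follows by rescaling.
\end{proof}

\end{document}
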